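\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent\textbf{Proof. }}
\newcommand{\fim}{\hfill$\blacksquare$\medskip}

\title{On the anisotropic collapse for the vector Zakharov system}
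\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth finite energy solutions of the three-dimensional vector
Zakharov system that collapse to a point in finite time, at the supersonic
self-similar rate and with a non-spherical dipole profile. The result holds
when the ratio $\alpha$ of the two dispersion coefficients is close to $1$.
The main step is a nondegeneracy theorem for the profile of the scalar model.
\end{abstract}

\section{Introduction}

This paper deals with the formation of singularities for the vector Zakharov
system
\begin{equation}\label{Z}
\left\{
\begin{array}{l}
iE_t+\nabla(\nabla\cdot E)-\alpha\,\nabla\times(\nabla\times E)=nE,\\
n_{tt}-\Delta n=\Delta|E|^2,
\end{array}\right.
\end{equation}
where $x\in\R^3$ and $\alpha>0$.

The system was introduced by Zakharov \cite{Z} to describe Langmuir waves in a
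plasma. The field $E$, with values in $\C^3$, is the envelope of the electric
field, and the real function $n$ is the fluctuation of the ion density. The
constant $\alpha$ is the ratio between the dispersion of transverse and of
longitudinal waves. With
$\cL=-\nabla\nabla\cdot{}+\alpha\nabla\times\nabla\times{}$, the mass
$\|E\|_{L^2}^2$ and the energy
\[
\int\Big(\cL E\cdot\bar E+n|E|^2+\tfrac12n^2
+\tfrac12\big||\nabla|^{-1}n_t\big|^2\Big)dx
\]
are conserved. If $\alpha=1$, then $\cL=-\Delta$, and for fields of constant
direction \eqref{Z} becomes the scalar Zakharov system.

Zakharov predicted that the field digs a cavity in the plasma, is trapped in
it, and collapses with it to a point. We place the singular time at $t=0$ and
approach it from the right. This is no restriction, since $(\bar E,n)(-t)$ is
a solution together with $(E,n)(t)$. The predicted law, called supersonic
collapse, is
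\begin{equation}\label{law}
E\approx\frac{e^{i\theta(t)}}{t}P\Big(\frac{x}{t^{2/3}}\Big),\qquad
n\approx\frac1{t^{4/3}}N\Big(\frac{x}{t^{2/3}}\Big),\qquad
\theta'\approx\frac{\omega}{t^{4/3}}
\end{equation}
(see \cite{Z}, \cite{BZS}, \cite{ZS}). Writing $\Lambda=y\cdot\nabla$, the
profile must solve
\begin{equation}\label{prof}
\left\{
\begin{array}{l}
(\cL+N+\omega)P=0,\\[2pt]
\frac29(\Lambda+2)(2\Lambda+7)N=\Delta|P|^2.
\end{array}\right.
\end{equation}

The rigorous theory has been developed for the scalar system. Glangetas and
Merle \cite{GM} found self-similar blow-up solutions in dimension two, and
Ghoul, Liu and Masmoudi \cite{GLM} proved that those with small parameter are
asymptotically stable. Krieger and Schmid \cite{KS} studied dimension four. In
dimension three, Merle \cite{M96} showed that radial solutions of negative
energy blow up in finite or infinite time, and Masselin \cite{Mas} constructed
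infinitely many radial solutions of the scalar version of \eqref{prof}. Very
recently Yin \cite{Yin} obtained smooth radial solutions of the scalar system
that follow \eqref{law}, and Liu \cite{Liu} proved that radial solutions of
negative energy blow up in finite time.

For the vector system, physical arguments and simulations describe a collapse
that is not spherical. The field is largest at the centre, the charge
$\nabla\cdot E$ forms a dipole, and the cavity is flattened in the direction
of the field (see \cite{DZ}, \cite{PSSW}, \cite{Rob}, \cite{SS}). System
\eqref{prof} is then no longer a system of ordinary differential equations.
As far as we know, neither such a profile nor a solution of \eqref{Z} obeying
\eqref{law} has been shown to exist for any $\alpha\ne1$. Our aim is to
construct both.

We need two definitions. Let $\ee$ be either $(0,0,1)$ (linear polarization)
or $(1,i,0)/\sqrt2$ (circular polarization). Let $\mathcal G$ be the group of
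all $g\in O(3)$ such that $g\ee=\chi(g)\ee$ for some $\chi(g)\in\C$. It
contains $-I$ and the rotations about the third axis.

\begin{defi}
A function $n$ is invariant if $n(gx)=n(x)$ for all $g\in\mathcal G$. A field
$E$ is equivariant if $gE(g^{-1}x)=\chi(g)E(x)$ for all $g\in\mathcal G$.
\end{defi}

Invariant functions and equivariant fields are even, so the divergence of an
equivariant field is odd. The constant equivariant fields are the multiples of
$\ee$. We write $H^\infty=\bigcap_kH^k(\R^3)$.

\begin{defi}
A solution $(P,N,\omega)$ of \eqref{prof} is an admissible profile if
\begin{enumerate}
\item[(i)] $\omega>0$, $N\in H^\infty$ is real and invariant, and $P\neq0$ is
an equivariant Schwartz field;
\item[(ii)] on equivariant fields, the operator $\cH=\cL+N+\omega$ is
nonnegative and has kernel $\C P$.
\end{enumerate}
\end{defi}

Our first result gives the profiles and their shape.

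\begin{theo}\label{t1}
There is $\delta>0$ such that, for $|\alpha-1|<\delta$ and for each of the two
polarizations, there is an admissible profile with
\[
|P(y)|^2=|P(0)|^2-A_\parallel\,y_3^2-A_\perp(y_1^2+y_2^2)+O(|y|^4),
\qquad A_\parallel,A_\perp>0.
\]
The difference $A_\parallel-A_\perp$ has the sign of $\alpha-1$ for linear
polarization and the opposite sign for circular polarization. In particular,
neither $|P|$ nor $N$ is radial if $\alpha\ne1$.
\end{theo}

Thus for $\alpha>1$ the linearly polarized profile is flattened along the
field near its centre, as the simulations indicate. The second result holds
for every $\alpha$.

\begin{theo}\label{t2}
Let $\alpha>0$ and let $(P,N,\omega)$ be an admissible profile. There exist
$t_0>0$, a real function $\theta$ with
$t^{4/3}\theta'(t)=\omega+O(t^{1/4})$, and a solution
$(E,n)\in C^\infty((0,t_0];H^\infty\times H^\infty)$ of \eqref{Z}, with finite
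energy and mass $\|P\|_{L^2}^2$, such that for every $k\geq0$
\[
\|t\,e^{-i\theta(t)}E(t,t^{2/3}\cdot)-P\|_{H^k}
+\|t^{4/3}n(t,t^{2/3}\cdot)-N\|_{H^k}\le C_k\,t^{1/4}.
\]
\end{theo}

If $(P,N,\omega)$ is admissible, so is
$(P(\mu\,\cdot),\mu^2N(\mu\,\cdot),\mu^2\omega)$ for every $\mu>0$. The two
theorems therefore have the following consequence.

\begin{coro}
Let $0<|\alpha-1|<\delta$ and $M>0$. System \eqref{Z} has smooth finite energy
solutions of mass $M$ that collapse according to \eqref{law} with a
non-spherical profile. As $t\downarrow0$ they satisfy
\[
|E(t)|^2\rightharpoonup M\delta_{x=0},\qquad
\|\nabla E(t)\|_{L^2}\sim t^{-2/3},\qquad \|n(t)\|_{L^2}\sim t^{-1/3}.
\]
\end{coro}

The constant $\delta$ is not explicit, and we do not reach the large values of
$\alpha$ that occur in nonrelativistic plasmas. For those values Theorem
\ref{t2} reduces the problem to the existence of an admissible profile, which
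remains open.

Our strategy has a parallel in the work of Farah and Pastor \cite[Section 6]{FP} on
periodic waves of the Schr\"odinger--Boussinesq system. They start from the one
value of a parameter at which their system reduces to a scalar equation with a
positive solution. They use this positivity to find the kernel of the coupled
linearization, restrict to even functions, and leave the reducible case by the
implicit function theorem. Here the reducible case is $\alpha=1$. The
linearization of \eqref{prof} is not self-adjoint, so their min-max argument
for the kernel is not available. We show instead that, on each spherical
harmonic, it becomes a system of ordinary differential equations that preserves
positivity. This part is in the spirit of Lenzmann's nondegeneracy proof for
the Hartree equation \cite{Len}. The harmonics of degree $0$ and $2$ require
explicit comparison functions, and the same argument gives the sign in Theorem
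\ref{t1}.

As in \cite{FP} and \cite{GSS}, the dynamics is controlled by the second
variation of the energy plus a multiple of the mass. This quantity is not
coercive here. We add to it a weak norm of the density, which is not conserved
but grows only at the rate $1/t$. The resulting loss of a power of $t$ is
absorbed by a very accurate approximate solution, as in Krieger, Schlag and
Tataru \cite{KST}. The exact solution is then obtained by the compactness
method of Merle \cite{M90}. We claim no novelty for the existence of collapse
when $\alpha=1$, which is due to Yin.

Section 2 contains notation and auxiliary lemmas. Theorem \ref{t1} is proved
in Section 3. The approximate solution is built in Section 4, and Section 5
completes the proof of Theorem \ref{t2}.

\section{Notations and Preliminaries}

We denote the $L^2$ norm by $\|\cdot\|$ and set
$\langle f,g\rangle=\int f\cdot\bar g$. The Schwartz class is $\cS$, and
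$\nabla^mg$ is the tensor of derivatives of order $m$. A quantity is
$O(t^\infty)$ if it is $O(t^K)$ for every $K$. Unless otherwise stated, fields
are equivariant and scalar functions on $\R^3$ are real and invariant.

The symbol of $\cL$ has eigenvalues $|\xi|^2$ and $\alpha|\xi|^2$. Hence
$\cJ=-\Delta\cL^{-1}$ is a positive invertible Fourier multiplier, homogeneous
of degree zero, with norm $\max\{1,\alpha^{-1}\}$. We put
\[
\cD(z)=\big(z-\tfrac43-\tfrac23\Lambda\big)\big(z-\tfrac73-\tfrac23\Lambda\big),
\]
so that $\partial_t^2[t^{z-4/3}g(x/t^{2/3})]=t^{z-10/3}(\cD(z)g)(x/t^{2/3})$.
The operator in the second line of \eqref{prof} is $\cD(0)$. It is injective
on continuous functions, and its inverse is
\[
Tg(y)=\frac32\int_0^1(s-s^{5/2})\,g(sy)\,ds .
\]
Minkowski's inequality gives
\begin{equation}\label{Tb}
\|\nabla^mTg\|\le\frac{9}{(2m+1)(2m+4)}\|\nabla^mg\|,\qquad m\ge0 .
\end{equation}
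The constant is at most $1/12$ if $m\ge4$.

We first recall the local theory, using the argument of Ozawa and Tsutsumi
\cite{OT}. Let $\cY^k=H^{k+1}\times H^k\times H^{k-1}$.

\begin{lemm}\label{lwp}
Data $(E,n,n_t)$ in $\bigcap_k\cY^k$ generate a unique maximal solution of
\eqref{Z}, smooth with values in every $\cY^k$. It can be continued as long as
its $\cY^3$ norm stays bounded. The mass and the symmetries above are
preserved.
\end{lemm}

\pf Consider the system
\[
E_t=F,\qquad iF_t=\cL F+nF+n_tE,\qquad n_{tt}-\Delta n=\Delta|\tilde E|^2,
\]
where $\tilde E=(1+\cL)^{-1}(iF+E-nE)$ and, initially, $iF=\cL E+nE$. For
$k\geq3$ this is a semilinear system for $(E,F,n,n_t)$ in
$H^{k-1}\times H^{k-1}\times H^k\times H^{k-1}$, with a locally Lipschitz
nonlinearity. The contraction principle gives a unique solution. The estimate
$\|fg\|_{H^j}\lesssim\|f\|_{L^\infty}\|g\|_{H^j}+\|f\|_{H^j}\|g\|_{L^\infty}$
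shows that its lifespan does not depend on $k$. Since $iF-\cL E-nE$ is constant
in time, $\tilde E=E$, and the system is equivalent to \eqref{Z}. The last
assertion follows from the first equation in \eqref{Z} and from uniqueness.
\fim

\begin{lemm}\label{agmon}
Let $\omega>0$ and $N\in H^\infty$. If $h\in H^2$ and
$(\cL+N+\omega)h\in\cS$, then $h\in\cS$.
\end{lemm}

\pf By ellipticity $h\in H^\infty$. Let $\phi=\min\{(A+|y|)^k,B\}$. Then
\[
\re\langle\cL h,\phi^2h\rangle\ge-C\big\||\nabla\phi|\,h\big\|^2
\ge-Ck^2A^{-2}\|\phi h\|^2 .
\]
Outside a ball $N+\omega\geq\omega/2$. For large $A$ this bounds $\|\phi h\|$
uniformly in $B$. Thus $|y|^kh\in L^2$ for all $k$, and interpolation gives the
result. \fim

For $m\ge2$ let $X_m=\{g\in H^m_{loc}:\nabla^mg\in L^2\}$. By the Sobolev
inequality, $X_m$ is the direct sum of its polynomials, which have degree less
than $m$, and the dilation invariant space
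\[
X_m^0=\{g\in X_m:\ \nabla^{m-1}g\in L^6,\ \ \nabla^kg(0)=0\text{ for }k\le m-2\}.
\]
Let $\pi$ be the projection onto the polynomials. We use the Hilbert norm
$(\|\nabla^mg\|^2+|\pi g|^2)^{1/2}$. On $X_m^0$, Morrey's inequality gives
$|\nabla^kg(y)|\lesssim|y|^{m-k-3/2}\|\nabla^mg\|$ for $k\le m-2$. So
multiplication by a Schwartz function is bounded from $X_m$ to $H^m$ and
compact from $X_m$ to $H^{m-1}$.

Let $(P,N,\omega)$ be admissible. Since $N$ vanishes at infinity, $0$ is an
isolated eigenvalue of $\cH$, and
\begin{equation}\label{gap}
\langle\cH w,w\rangle\ge c\|w\|_{H^1}^2-C|\langle w,P\rangle|^2 .
\end{equation}
Let $R$ be the inverse of $\cH$ on $P^\perp$, extended by $RP=0$. It maps $H^k$
to $H^{k+2}$ and, by Lemma \ref{agmon}, $\cS$ to $\cS$. Define
\[
\cK g=-2\Delta\re\big(\bar P\cdot R(gP)\big),\qquad
\cB g=2\re\big(\bar P\cdot\cJ(gP)\big),
\]
and $b=2\max\{1,\alpha^{-1}\}\|P\|_{L^\infty}^2$.

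\begin{lemm}\label{ess}
Let $m\geq2$. The operators $\cK:X_m\to H^m$ and $\cK-\cB:X_m\to H^{m+1}$ are
bounded. If $g_j\rightharpoonup0$ in $X_m$, then $\cK g_j\to0$ in $H^{m-1}$ and
\[
\|\nabla^m\cK g_j\|\le b\,\|\nabla^mg_j\|+o(1).
\]
\end{lemm}

\pf The field $h=R(gP)$ satisfies $\cL h=gP-cP-(N+\omega)h$ with
$c=\langle gP,P\rangle/\|P\|^2$. Expanding $\Delta(\bar P\cdot h)$ and using
$\Delta h=-\cJ\cL h$, we get
\[
\|(\cK-\cB)g\|_{H^{k+1}}\lesssim\|gP\|_{H^k},\qquad k\ge0 .
\]
This proves the boundedness. If $g_j\rightharpoonup0$, then $g_j\phi\to0$ in
$H^{m-1}$ for every $\phi\in\cS$. Hence $(\cK-\cB)g_j\to0$ in $H^m$ and
$\cB g_j\to0$ in $H^{m-1}$. Moreover, all terms of $\nabla^m\cB g_j$ tend to
zero in $L^2$ except $2\re(\bar P\cdot\cJ(P\nabla^mg_j))$. \fim

We use this lemma through the following standard fact. If a bounded operator on
a separable Hilbert space satisfies $\limsup\|Ag_j\|\le c$ for all weakly null
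sequences of unit vectors, then for each $c'>c$ it is the sum of a finite rank
operator and an operator of norm less than $c'$.

The last lemma does not require admissibility, since $\cB$ and $b$ depend only
on $P$ and $\alpha$.

\begin{lemm}\label{reg}
Let $m\ge4$, $P\in H^{m+1}$ and $b<12$. If $g\in H^m$ and
$g-T\cB g\in H^{m+1}$, then $g\in H^{m+1}$.
\end{lemm}

\pf Put $\mu_f(d)=\sup_{|h|\le d}\|\nabla^m(f(\cdot+h)-f)\|$. As in
\eqref{Tb}, $\mu_{Tf}\le\mu_f/12$. For $f\in H^m$ we have
$\nabla^m(Pf)-P\nabla^mf\in H^1$, and $P$ is Lipschitz. Therefore
$\mu_{Pf}(d)\le\|P\|_{L^\infty}\mu_f(d)+Cd$. Since $\cJ$ commutes with
translations, we obtain $\mu_g(d)\le\frac b{12}\mu_g(d)+Cd$. Thus
$\mu_g(d)=O(d)$, which means that $\nabla^{m+1}g\in L^2$. \fim

\section{Self-similar profiles}

For $\alpha=1$ and $P=U\ee$ with $U$ real, system \eqref{prof} becomes
\begin{equation}\label{sc}
\Delta U=(\omega+N)U,\qquad N=T\Delta\rho,\qquad\rho=U^2 .
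\end{equation}
For smooth $g$ with $g(0)=0$ set $Sg(y)=3\int_0^1(s^{-1}-s^{1/2})g(sy)\,ds$.
Then
\begin{equation}\label{S}
\Lambda(2\Lambda+3)Sg=9g,\qquad\Delta Sg=2T\Delta g .
\end{equation}
Let $U$ be radial, $r=|y|$, $a=\rho(0)$ and $\Phi=\frac12S(\rho-a)$. The second
equation in \eqref{sc} says that $N=\Delta\Phi$. Since
$r^2\Delta=\Lambda(\Lambda+1)$ on radial functions, it can be written as
\begin{equation}\label{NI}
r^2N=\frac94\,\cI(\rho-a),\qquad
\cI g(r)=g(r)-\frac12\int_0^1s^{1/2}g(sr)\,ds .
\end{equation}
The operator $\cI$ commutes with $\Lambda$. If $g$ is nondecreasing on $[0,r]$,
then $\cI g(r)\ge\frac23g(r)$.

\subsection{Existence of the radial profile}

Radial solutions of \eqref{sc} were constructed by Masselin \cite{Mas} by
shooting. We include a short proof, because the bounds on $a$ are essential
later.

\begin{prop}\label{rad}
System \eqref{sc} has a radial solution with $\omega>0$, $U\in\cS$,
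$N\in H^\infty$, $U>0$, $U'<0$ for $r>0$, and
\begin{equation}\label{a}
14<9a<44 .
\end{equation}
Near the origin $U=\sqrt a\,(1+u_1r^2+r^4+\cdots)$ with $u_1<0$.
\end{prop}

\pf We look for $U=\sqrt a\sum u_kr^{2k}$ with $u_0=1$. By \eqref{NI},
\[
(2k+2)(2k+3)u_{k+1}=\omega u_k+
a\sum_{\substack{i+j+l=k+1\\ i+j\ge1}}\mu_{i+j-1}\,u_iu_ju_l,
\qquad\mu_k=\frac{9(2k+3)}{2(4k+7)} .
\]
For $k=0$ and $k=1$ these relations amount to
\[
\omega=\tfrac37(14-9a)u_1,\qquad10(44-9a)u_2=3(44+15a)u_1^2 .
\]
For $14\le9a\le44$ we take $u_2=1$. This determines $u_1\le0$ and $\omega\ge0$
as continuous functions of $a$. For $k\ge2$, the total coefficient of $u_{k+1}$
is $(2k+3)\big(2k+2-\frac{9a}{4k+7}\big)\ge ck^2$. The rest of the sum consists
of $O(k^2)$ products, each with at least two nonzero indices. Hence
$|u_k|\le B_0B_1^{k-1}$ for $k\geq1$, by induction, if $B_0$ and $B_1/B_0$ are
large. The series converges near $0$, uniformly in $a$. For $r>0$, the
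equations form a regular differential system for $U$, $U'$ and
$\int_0^rs^{1/2}\rho\,ds$. So we have a maximal solution, which depends
continuously on $a$.

Let $A_-$ be the set of $a$ for which $U$ has a zero $r_0$ with $U'<0$ on
$(0,r_0]$. Let $A_+$ be the set of $a$ for which $U'(r_0)>0$ at some $r_0$ with
$U>0$ on $[0,r_0]$. These sets are disjoint and open in $[14/9,44/9]$. We have
$44/9\in A_+$, because there $u_1=0$.

For $a=14/9$ we have $\omega=0$ and $u_1<0$. While $U$ is positive and
decreasing, \eqref{NI} gives $(r^2U')'\le\frac32(\rho-a)U<0$, so $U'$ stays
negative. Suppose that $U$ never vanishes. If $U(\infty)>0$, then
$(r^2U')'\le-c$ for large $r$, which is impossible. If $U(\infty)=0$, then
$r^2N\le-2$ for large $r$, and $U$ oscillates by Sturm's comparison theorem.
Thus $14/9\in A_-$.

By connectedness, some $a$ satisfying \eqref{a} lies in neither set. For this
value $\omega>0$ and $u_1<0$. Put $W=\omega+N$. Suppose that $U'$ has a first
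positive zero $r_1$ and that $U>0$ on $[0,r_1]$. Since $a\notin A_+$, the
function $U'$ has a local maximum at $r_1$. This gives $W(r_1)=0$ and
$W'(r_1)\le0$. On the other hand, at $r_1$,
\[
r^3W'=\Lambda(r^2W)=2\omega r^2+\tfrac94\cI(\Lambda\rho)>0,
\]
because $\Lambda\rho$ vanishes at $r_1$ and is negative on $(0,r_1)$. This is a
contradiction. As $a\notin A_-$, and $U$ and $U'$ cannot vanish together, we
conclude that $U>0>U'$. In particular the solution is global.

Finally, $N=O(r^{-2})$ by \eqref{NI}. So the bounded solution $U$ of
$\Delta U=WU$ decays exponentially, and so does $U'$. Differentiating
\eqref{NI} and the equation in turn, we get $U\in\cS$ and $N\in H^\infty$. \fim

We fix this solution, and set $\Sigma=(U''-U'/r)/U$.

\begin{lemm}\label{mono}
We have $\Sigma>0$ and $N'>0$ for $r>0$. Moreover, $\Sigma=8r^2+O(r^4)$ and
$N''(0)>0$.
\end{lemm}

\pf The expansion of $\Sigma$ follows from that of $U$. Suppose that $\Sigma>0$
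on $(0,r_1)$. Then $U'/r$ is increasing there, and so is $\rho'/r=2U\,U'/r$.
The function $\Gamma=r\rho'-2(\rho-a)$ satisfies $\Gamma(0)=0$ and
$\Gamma'=r^2(\rho'/r)'$. Applying $\Lambda-2$ to \eqref{NI}, we find
\[
r^3N'=\tfrac94\cI\Gamma\ge\tfrac32\Gamma>0\qquad\text{on }(0,r_1].
\]
Since $\Gamma=2a(u_1^2+2)r^4+O(r^6)$, this also gives $N''(0)>0$.

It remains to see that $\Sigma(r_1)>0$. We have $U\Sigma=WU-3U'/r$, which is
positive if $W(r_1)\ge0$. If $W(r_1)<0$, then $WU$ is strictly increasing on
$[0,r_1]$. Hence $3U'/r=3r^{-3}\int_0^rs^2WU\,ds<WU$ at $r_1$. \fim

\subsection{Spectral analysis}

Let $\cH_*=-\Delta+N+\omega$ act on scalar functions. Since $U>0$ and
$\cH_*U=0$, this operator is nonnegative and its kernel is spanned by $U$.
Hence $(U\ee,N,\omega)$ is admissible for $\alpha=1$, with $b=2a<12$. The
purpose of this subsection is to prove that it is nondegenerate.

\begin{theo}\label{nondeg}
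For $\alpha=1$ and the profile $(U\ee,N,\omega)$, the operator $I-T\cK$ is
invertible on the invariant functions of $H^4$.
\end{theo}

Put $p=-\Lambda\rho/\rho$, which is positive for $r>0$ and is $O(r^2)$ at the
origin. For a smooth even function $h$ of $r$ with $h(0)=0$, define
\[
\cA_\ell h=\big(\Lambda^2+\Lambda-\ell(\ell+1)\big)\big(h-S(\rho h)\big)-p\Lambda h .
\]
We have $\cH_*(Uf)=-U^{-1}\nabla\cdot(\rho\nabla f)$. Together with \eqref{S},
this gives, for a spherical harmonic $Y$ of degree $\ell$ and smooth $hY$,
\begin{equation}\label{red}
\cH_*(UhY)+2U\,T\Delta(\rho hY)=-r^{-2}U\,(\cA_\ell h)\,Y .
\end{equation}
We write $F\succ0$ if $F\ge0$ and $\lim_{r\to0}F(r)/r^4>0$.

\begin{lemm}\label{pos}
Assume that $h=O(r^4)$ at the origin and that $r^2\rho h'\to0$ at infinity.
\begin{enumerate}
\item[(i)] If $\cA_\ell h=0$, then $h=0$.
\item[(ii)] If $\ell\in\{0,2\}$, then $\cA_\ell h\succ0$ is impossible.
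\end{enumerate}
\end{lemm}

\pf Let $\varphi=S(\rho h)$, $\eta=h-\varphi$ and $F=\cA_\ell h$. Then
\begin{equation}\label{coop}
(r^{5/2}\varphi')'=\tfrac92r^{1/2}\rho\,(\varphi+\eta),\qquad
(r^2\rho\eta')'=\rho\big(\ell(\ell+1)\eta+p\,r\varphi'+F\big).
\end{equation}
Suppose that $F=0$ and that $h$ vanishes to infinite order at $0$. The vector
$V=(\varphi,\Lambda\varphi,\eta,\Lambda\eta)$ does the same, and
$|\Lambda V|\le C|V|$ near $0$. Hence $V=0$.

Otherwise, let $h_kr^k$, $k\ge4$, be the first nonzero Taylor term of $h$. The
corresponding coefficients of $\varphi$ and $\eta$ are
\[
\varphi_k=\frac{9a}{k(2k+3)}\,h_k,\qquad
\eta_k=\Big(1-\frac{9a}{k(2k+3)}\Big)h_k .
\]
Since $k(2k+3)\ge44>9a$, both have the sign of $h_k$. In case (i) we may assume
that $h_k>0$. In case (ii) we have $(20-\ell(\ell+1))\eta_4=\lim F/r^4>0$, so
$k=4$ and $h_4>0$.

Thus $\varphi,\varphi',\eta,\eta'$ are positive for small $r>0$. As long as
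they are positive, the right sides in \eqref{coop} are nonnegative. Hence they
stay positive, and $r^2\rho\eta'$ is nondecreasing. Since $h'\ge\eta'$, this
contradicts $r^2\rho h'\to0$. \fim

The condition at infinity holds if $h-c=\psi/U$ for a constant $c$ and a
function $\psi$ that decays rapidly with its derivative. Indeed,
$r^2\rho h'=r^2(U\psi'-U'\psi)$.

Functions of order $r^2$ are not covered by the lemma, and by \eqref{a} the
sign argument fails for them. We handle them by comparison with
\[
h_*=-\Lambda U/U=2|u_1|r^2+O(r^4).
\]

\begin{lemm}\label{comp}
We have $\cA_0h_*=-2\omega r^2$ and $\cA_2h_*=-F_*$, where $F_*\succ0$.
\end{lemm}

\pf Differentiating the scaling symmetry of \eqref{sc} gives
\[
\cH_*\Lambda U+2U\,T\Delta(U\Lambda U)=-2\omega U .
\]
By \eqref{red}, this is the first identity. Next, $S(\rho h_*)=-\Lambda\Phi$,
so
\[
F_*=2\omega r^2+6(h_*+\Lambda\Phi)=6\Lambda\Big(\Phi+\frac{\omega r^2}{6}-\log U\Big).
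\]
The Laplacian of the function in parentheses is
$N+\omega-\Delta U/U+(U'/U)^2=(U'/U)^2$. Therefore
\[
F_*(r)=\frac6r\int_0^rs^2\Big(\frac{U'(s)}{U(s)}\Big)^2ds\succ0 .
\]
\fim

\noindent\textbf{Proof of Theorem \ref{nondeg}.} By Lemma \ref{ess} and
\eqref{Tb}, $T\cK$ is the sum of a finite rank operator and an operator of norm
less than $1$ on $H^4$. So it suffices to prove injectivity.

Let $\nu=T\cK\nu$. Lemmas \ref{ess} and \ref{reg} give $\nu\in H^\infty$. Write
$-R(\nu U\ee)=\psi\ee$. Then $\psi\in\cS$ is real and, for some constant
$\varpi$,
\[
\cH_*\psi+(\nu+\varpi)U=0,\qquad\nu=2T\Delta(U\psi),\qquad\langle\psi,U\rangle=0 .
\]
These equations decouple in spherical harmonics, and only even degrees occur.
Let $Uh(r)Y$ be a component of $\psi$ of degree $\ell$. The function $h$ is
smooth, even and $O(r^\ell)$. We show that it vanishes.

\emph{Case $\ell\ge4$.} By \eqref{red}, $\cA_\ell h=0$, and Lemma \ref{pos}(i)
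applies.

\emph{Case $\ell=2$.} Again $\cA_2h=0$. Choose $c$ so that
$\tilde h=h-ch_*=O(r^4)$. Then $\cA_2\tilde h=cF_*$. Lemma \ref{pos}(ii),
applied to $\pm\tilde h$, gives $c=0$. Then part (i) gives $h=0$.

\emph{Case $\ell=0$.} Take $Y=1$, let $h_0=h(0)$, and choose $c$ so that
$\tilde h=h-h_0-ch_*=O(r^4)$. Using \eqref{red}, $T\Delta\rho=N$ and Lemma
\ref{comp}, we get
\[
\cA_0\tilde h=r^2(2h_0N+\varpi+2c\omega).
\]
The left side is $O(r^4)$, so the right side equals $2h_0r^2(N-N(0))$. By Lemma
\ref{mono}, $r^2(N-N(0))\succ0$. Lemma \ref{pos} now gives $h_0=0$, and then
$\tilde h=0$. So the radial component of $\psi$ is $-c\Lambda U$. Since
$\langle\Lambda U,U\rangle=-\frac32\|U\|^2$, the orthogonality condition forces
$c=0$.

Thus $\psi=0$, and hence $\nu=0$. \fim

\subsection{Existence of anisotropic profiles}

\noindent\textbf{Proof of Theorem \ref{t1}.} Denote the radial profile by
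$(U,N_*,\omega_*)$. On equivariant fields, $-\omega_*$ is the lowest eigenvalue
of $-\Delta+N_*$, and it is simple and isolated. By perturbation theory
\cite[Chapter VII]{Kato}, for $(N,\alpha)$ near $(N_*,1)$ in $H^4\times\R$ the
lowest eigenvalue $-\omega<0$ of $\cL+N$ is simple as well. Normalize the
eigenfunction $P[N,\alpha]$ by $\|P\|=\|U\|$ and $\langle P,U\ee\rangle>0$. It
depends smoothly on $(N,\alpha)$ with values in $H^2$ and, by the equation,
with values in $H^6$. Therefore
\[
(N,\alpha)\longmapsto N-T\Delta\big|P[N,\alpha]\big|^2
\]
is a smooth map into $H^4$. It vanishes at $(N_*,1)$, where its derivative in
$N$ is $I-T\cK$. Theorem \ref{nondeg} and the implicit function theorem give a
smooth curve $\alpha\mapsto(P,N,\omega)\in H^6\times H^4\times\R$ of solutions
of \eqref{prof}. For $\alpha$ near $1$ we still have $b<12$.

Suppose that $N\in H^m$ with $m\ge4$. Then $P\in H^{m+2}$ and
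$\Delta P=\cJ((N+\omega)P)$. Hence
\[
N-T\cB N=2T\big(\omega\re(\bar P\cdot\cJ P)+|\nabla P|^2\big)\in H^{m+1},
\]
and $N\in H^{m+1}$ by Lemma \ref{reg}. So $N\in H^\infty$, and $P\in\cS$ by
Lemma \ref{agmon}. The profile is admissible.

The function $|P|^2$ is even and axially symmetric, so its Taylor expansion has
the stated form. At $\alpha=1$ we have $A_\parallel=A_\perp=2a|u_1|$. Let a dot
denote the derivative in $\alpha$ at $\alpha=1$, and put
$\psi=\re(\bar\ee\cdot\dot P)$. The derivative of $|P|^2$ is $2U\psi$, and
$\dot N=2T\Delta(U\psi)$. Also,
\[
\cH_*\psi+(\dot N+\dot\omega)U+\bar\ee\cdot\nabla\times\nabla\times(U\ee)=0 .
\]
Since $\dot N-T\cK\dot N\in H^\infty$, Lemmas \ref{agmon}--\ref{reg} give
$\dot N\in H^\infty$ and $\psi\in\cS$. The last term of the equation is a
radial function plus $U\Sigma Y$, where
\[
Y=|\ee\cdot y|^2/r^2-\tfrac13 .
\]
This function spans the invariant harmonics of degree $2$. If $UhY$ is the
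corresponding component of $\psi$, then \eqref{red} gives $\cA_2h=r^2\Sigma$.
Choose $c$ with $h-ch_*=O(r^4)$. Then
\[
\cA_2(h-ch_*)=r^2\Sigma+cF_* .
\]
By Lemmas \ref{mono} and \ref{comp}, the right side is $\succ0$ if $c\ge0$. So
Lemma \ref{pos}(ii) gives $c<0$.

The trace-free quadratic Taylor term of $2U\psi$ is therefore a negative
multiple of $r^2Y$. For linear polarization $r^2Y=y_3^2-r^2/3$, and for
circular polarization $r^2Y=-\frac12(y_3^2-r^2/3)$. Hence
$\dot A_\parallel-\dot A_\perp$ is positive in the first case and negative in
the second. Finally, if $N$ were radial, then $\Delta|P|^2=\cD(0)N$ would be
radial, and so would $|P|^2$. \fim

\section{Approximate solutions}

From now on $\alpha>0$ is arbitrary, $(P,N,\omega)$ is admissible, $M=\|P\|^2$
and $\lambda=t^{-2/3}$.

\begin{prop}\label{app}
For small $t>0$ there are a smooth real function $\theta(t)$, a smooth
equivariant field $q(t,x)$ and a smooth invariant function $n_a(t,x)$, the last
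two supported in $|x|\le3$, with the following properties.
\begin{enumerate}
\item[(i)] $\|q\|^2=M$, $(\partial_t^2-\Delta)n_a=\Delta|q|^2$, and
\[
f:=(\cL+n_a+\theta')q-iq_t
\]
is $O(t^\infty)$, uniformly in $x$, together with all its derivatives.
\item[(ii)] For every $k$,
\[
\|tq(t,t^{2/3}\cdot)-P\|_{H^k}+\|t^{4/3}n_a(t,t^{2/3}\cdot)-N\|_{H^k}
+|t^{4/3}\theta'-\omega|\lesssim t^{1/4}.
\]
\item[(iii)] For all $j$, $\beta$ and $2\le s\le\infty$,
\[
\|\partial_t^j\partial_x^\beta q\|_{L^s}\lesssim t^{-1-j}\lambda^{|\beta|-3/s},\quad
|\partial_t^j\partial_x^\beta n_a|\lesssim t^{-j}\lambda^{2+|\beta|},\quad
|\partial_t^j\theta'|\lesssim t^{-j}\lambda^2 .
\]
\end{enumerate}
\end{prop}

We first solve the linear equation that appears at each order. Let $\cX$ be the
space of functions that belong to $X_m$ for all large $m$. Its elements are
smooth and their derivatives grow at most polynomially. It contains $N$ and the
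invariant Schwartz functions, and it is preserved by $\Delta$. We write
$\cX[\sigma]$ for the polynomials in $\sigma$ with coefficients in $\cX$, and
similarly for other spaces.

\begin{lemm}\label{solve}
For $z_0\in\R$ and $G\in\cX[\sigma]$, there is $g\in\cX[\sigma]$ with
$\big(\cD(\partial_\sigma+z_0)-\cK\big)g=G$.
\end{lemm}

\pf We may assume that $G=\sigma^lG_0$ with $G_0\in\cX$. We complexify $X_m$
and $\cK$. With $\zeta=\frac32z-2$, we have
$\cD(z)=\frac49(\Lambda-\zeta)(\Lambda-\zeta+\frac32)$. On $X_m^0$, the formula
$\int_0^1s^{-\zeta-1}g(sy)\,ds$ defines a right inverse of $\Lambda-\zeta$ for
$\re\zeta<m-\frac32$, of norm at most $(m-\frac32-\re\zeta)^{-1}$. So $\cD(z)$
has a holomorphic right inverse on $X_m^0$, with
\[
\|\cD(z)^{-1}\|\le\tfrac94\big(m-\tfrac32-\re\zeta\big)^{-2}.
\]
By Lemma \ref{ess}, $\cK=\cK'+\cK''$ on $X_m$, where $\|\cK'\|\le b+1$ and
$\cK''$ has finite rank. The constant $b$ does not depend on $m$. Hence, for
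all large $m$, we have $\|\cK'\cD(z)^{-1}(1-\pi)\|\le\frac12$ in the half-plane
$\re z<z_0+1$. Put $B(z)=\cD(z)^{-1}(1-\pi)+\pi$. Then
\[
\mathcal M(z):=(\cD(z)-\cK)B(z)=I-\cK'\cD(z)^{-1}(1-\pi)-C(z),
\]
where $C(z)$ is holomorphic and of finite rank.

As $z\to-\infty$ on the real axis, the same integral formulas invert $\cD(z)$
on all of $X_m$, with norm tending to zero. So $\mathcal M(z)$ is invertible
for such $z$. By the analytic Fredholm theorem \cite[Theorem VI.14]{RS},
$\mathcal M(z)^{-1}$ is meromorphic in the half-plane. The function
$Z(z)=B(z)\mathcal M(z)^{-1}G_0$ satisfies $(\cD(z)-\cK)Z(z)=G_0$. For very
negative $z$ it equals $\cD(z)^{-1}\sum_k(\cK\cD(z)^{-1})^kG_0$. By analytic
continuation it does not depend on $m$, and its Laurent coefficients lie in
$\cX$. The real part of
\[
\operatorname*{Res}_{z=z_0}\ l!\,(z-z_0)^{-l-1}e^{(z-z_0)\sigma}Z(z)
\]
is the required polynomial. \fim

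\noindent\textbf{Proof of Proposition \ref{app}.}

\emph{Step 1: formal solution.} Put $y=\lambda x$, $\sigma=\log t$ and
$\epsilon=t^{1/3}$. Write $E=e^{i\theta}t^{-1}Q$, $n=t^{-4/3}V$ and
$\theta'=t^{-4/3}\Omega$. Then \eqref{Z} and the mass constraint become
\begin{gather}
(\cL+V+\Omega)Q=i\epsilon(\partial_\sigma-\Lambda_0)Q,\qquad\|Q\|^2=M,\label{f1}\\
\cD(\partial_\sigma)V=\epsilon^2\Delta V+\Delta|Q|^2,\label{f2}
\end{gather}
where $\Lambda_0=1+\frac23\Lambda$ is skew-symmetric. We look for formal series
\[
(Q,V,\Omega)=\sum_{j\ge0}\epsilon^j(Q_j,V_j,\Omega_j),\qquad
(Q_j,V_j,\Omega_j)\in\cS[\sigma]\times\cX[\sigma]\times\R[\sigma],
\]
with first term $(P,N,\omega)$. Terms with negative index are zero. Suppose
that \eqref{f1}--\eqref{f2} hold at all orders below $j\geq1$. At order $j$,
the first equation reads $\cH Q_j+(V_j+\Omega_j)P=F_j$, where
\[
F_j=i\Big(\partial_\sigma+\frac{j-1}3-\Lambda_0\Big)Q_{j-1}
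-\sum_{0<k<j}(V_k+\Omega_k)Q_{j-k}\in\cS[\sigma].
\]

We claim that $\langle F_j,P\rangle$ is real. For the series truncated before
order $j$, the residual in the first equation is $-\epsilon^jF_j$ plus higher
orders. The imaginary part of its inner product with the truncated $Q$ is
$-\frac\epsilon2\partial_\sigma\|Q\|^2$. This starts at order $j+1$, because
$\|Q\|^2-M$ starts at order $j$. The claim follows.

Consequently, for any $V_j$, both equations in \eqref{f1} hold at order $j$
with
\[
\Omega_j=\frac{\langle F_j-V_jP,P\rangle}{M},\qquad Q_j=R(F_j-V_jP)+c_jP,
\]
where $c_j=-\frac1{2M}\sum_{0<k<j}\langle Q_k,Q_{j-k}\rangle$ is real. Equation
\eqref{f2} at order $j$ is then
\begin{multline*}
\big(\cD(\partial_\sigma+\tfrac j3)-\cK\big)V_j\\
=\Delta\Big(V_{j-2}+2\re(\bar P\cdot RF_j)+2c_j|P|^2
+\sum_{0<k<j}Q_k\cdot\bar Q_{j-k}\Big).
\end{multline*}
The right side is known, and Lemma \ref{solve} provides $V_j$.

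\emph{Step 2: bounds away from the core.} Let $d=(t^4+|x|^6)^{1/6}$. We say
that $g\in\cF^\mu$ if, for all $k$ and $\beta$,
\[
|\partial_t^k\partial_x^\beta g|\le C_{k,\beta}\,d^{\,\mu-3k/2-|\beta|}
\]
for small $t>0$ and $|x|\le4$. Set $\cF^{\mu-}=\bigcap_{\mu'<\mu}\cF^{\mu'}$.
Regard
\[
n_j=t^{(j-4)/3}V_j,\qquad\rho_j=t^{(j-6)/3}\sum_{0\le k\le j}Q_k\cdot\bar Q_{j-k}
\]
as functions of $(t,x)$. Rapid decay in $y$ gives $\rho_j\in\cF^{(j/2-3)-}$,
and \eqref{f2} gives
\begin{equation}\label{nj}
\partial_t^2n_j=\Delta n_{j-2}+\Delta\rho_j .
\end{equation}
We claim that $n_j\in\cF^{(j/2-2)-}$. In the region $|x|\le t^{2/3}$ the bounds
follow from the smoothness of $V_j$. In the region $t<|x|^{3/2}$, the bounds
with $k\ge2$ follow from \eqref{nj} by induction on $j$. Those with $k=1$ and
$k=0$ follow by integrating in time from $|x|^{3/2}$. No logarithm occurs for
$j=0$, so $n_0\in\cF^{-2}$.

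\emph{Step 3: summation.} Let $\kappa$ be a smooth cutoff, equal to $1$ on
$[0,1]$ and to $0$ on $[2,\infty)$. The functions $\kappa(d/\delta')$ are
bounded in $\cF^0$, uniformly in $\delta'$. As in Borel's lemma, if
$1=\delta_0>\delta_1>\cdots$ tend to zero fast enough, then
$n^\flat=\sum_j\kappa(d/\delta_j)n_j$ satisfies
\begin{equation}\label{borel}
n^\flat-\sum_{j<J}n_j\in\cF^{(J/2-2)-}\qquad\text{for every }J .
\end{equation}
In the same way, the sums $Q^\flat=\sum\kappa(t/\delta_j)\epsilon^jQ_j$ and
$\Omega^\flat=\sum\kappa(t/\delta_j)\epsilon^j\Omega_j$ have the formal series
as asymptotic expansions, in $\cS$ and in $\R$, with all
$\sigma$-derivatives. We set
\[
\theta'=t^{-4/3}\Omega^\flat,\qquad q=c(t)\,\kappa(|x|)\,t^{-1}Q^\flat,
\]
where $c(t)>0$ is chosen so that $\|q\|^2=M$. The cutoff $\kappa(|x|)$ changes
$Q^\flat$ by $O(t^\infty)$ in $\cS$. By the mass constraint in \eqref{f1},
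$c-1=O(t^\infty)$. Both statements persist after differentiation in $t$.

By \eqref{nj} and \eqref{borel}, the error
$e=(\partial_t^2-\Delta)n^\flat-\Delta|q|^2$ lies in every $\cF^\mu$. It is
supported in $|x|\le2$. So it extends smoothly to $t=0$ and vanishes to
infinite order at $(0,0)$. Let $\tilde n$ solve
$(\partial_t^2-\Delta)\tilde n=-e$ with zero data at $t=0$. Then $\tilde n$ is
smooth and is supported in $|x|\le3$ for $t\le1$. The equation shows that all
its derivatives vanish at $(0,0)$, so it lies in every $\cF^\mu$.

Thus $n_a=n^\flat+\tilde n$ solves the wave equation exactly and still
satisfies \eqref{borel}. Since $Q^\flat$ decays rapidly in $y$, \eqref{f1} and
\eqref{borel} show that each derivative of $f$ is $O(t^{J/3-C})$, for every
$J$, with $C$ independent of $J$. This proves (i).

Part (iii), and the bounds for $q$ and $\theta'$ in (ii), follow from the
expansions and from $n_a\in\cF^{-2}$. For the remaining bound, note that
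$n_a-\kappa(d)n_0\in\cF^{-13/8}$. After rescaling, its $H^k$ norm is
$O(t^{1/3-1/12})=O(t^{1/4})$. Also, $N=T\Delta|P|^2$ gives
$|\partial^\beta N|\lesssim(1+|y|)^{-2-|\beta|}$. So $(1-\kappa(d))n_0$
contributes $O(t^{1/3})$. \fim

\section{Energy estimates and collapse}

Put $E_a=e^{i\theta}q$. For $0<t_*<t_0$, let $(E,n)$ be the solution given by
Lemma \ref{lwp} with data $(E_a,n_a,\partial_tn_a)$ at time $t_*$. Set
\[
v=E-E_a,\qquad\nu=n-n_a,\qquad Z_k=\|(v,\nu,\nu_t)\|_{\cY^k}.
\]
We have $\nu=\Delta\Psi$, where $\Psi$ has zero data at $t_*$ and solves
\[
\Psi_{tt}-\Delta\Psi=\varrho:=|E|^2-|q|^2 .
\]
We work on the part of $[t_*,t_0]$ where the solution exists. All constants in
this section are independent of $t_*$.

\begin{lemm}\label{low}
If $t_0$ is small, then $Z_0+\|\nabla\Psi_t\|=O(t^\infty)$.
\end{lemm}

\pf While $\langle E,E_a\rangle\ne0$, let $\gamma$ be its argument, with
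$\gamma(t_*)=0$. Write $E=e^{i\theta+i\gamma}(q+w)$. Since
$\|E\|^2=\|q\|^2=M$,
\begin{equation}\label{orth}
\langle w,q\rangle=-\tfrac12\|w\|^2 .
\end{equation}
With $\cH_a=\cL+n_a+\theta'$, the equation for $w$ is
\begin{equation}\label{w}
iw_t=\cH_aw+(\nu+\gamma')(q+w)+f .
\end{equation}
Define $\|w\|_\lambda^2=\|\nabla w\|^2+\lambda^2\|w\|^2$ and
\[
D^2=\|w\|_\lambda^2+\|\nu\|^2+\|\nabla\Psi_t\|^2+t^{-2}\|\nabla\Psi\|^2 .
\]
We argue on an interval $[t_*,t_1]$ where $D\le t$. There
$|\langle E,E_a\rangle|\ge M/2$, by \eqref{orth}.

\emph{Coercivity.} Let $\tilde w(y)=t\,w(t^{2/3}y)$, so that
$\|\tilde w\|=\|w\|$. By \eqref{orth} and Proposition \ref{app}(ii),
$|\langle\tilde w,P\rangle|\lesssim t^{1/4}\|w\|$. The rescaled operator
$\lambda^{-2}\cH_a$ differs from $\cH$ by a potential of size $O(t^{1/4})$.
Hence \eqref{gap} gives $\langle\cH_aw,w\rangle\sim\|w\|_\lambda^2$. Next,
$\varrho=2\re(\bar q\cdot w)+|w|^2$. Integrating by parts in the first term,
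\[
\Big|\int\nu\varrho\Big|\lesssim t^{-1}\|\nabla\Psi\|\,\|w\|_\lambda+D^3 .
\]
So, for a large fixed $B$ and small $t_0$,
\[
\mathcal E:=\langle\cH_aw,w\rangle+\int\nu\varrho+\tfrac12\|\nu\|^2
+\tfrac12\|\nabla\Psi_t\|^2+Bt^{-2}\|\nabla\Psi\|^2\ \sim\ D^2 .
\]

\emph{The phase.} Take the real part of the inner product of \eqref{w} with
$q$. By \eqref{orth}, $\im\langle w_t,q\rangle=-\im\langle w,q_t\rangle$. Also,
$\cH_aq=iq_t+f$. Therefore
\[
|\gamma'|\lesssim\|w\|\,\|q_t\|
+\|\nabla\Psi\|\,\big\|\nabla\big((q+w)\cdot\bar q\big)\big\|+O(t^\infty).
\]
By Proposition \ref{app}(iii), $\|q_t\|\lesssim t^{-1}=\lambda^{3/2}$ and the
last norm is $O(\lambda/t)$. Hence
\begin{equation}\label{gamma}
|\gamma'|\lesssim\lambda D+O(t^\infty).
\end{equation}

\emph{Growth of $\mathcal E$.} The wave equation gives
$\frac12\frac d{dt}(\|\nu\|^2+\|\nabla\Psi_t\|^2)=-\int\nu_t\varrho$. This
cancels one term in the derivative of $\int\nu\varrho$. By \eqref{w}, the terms
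containing $w_t$ add up to
\[
2\re\langle\cH_aw+\nu(q+w),w_t\rangle
=-2\gamma'\re\langle q+w,w_t\rangle-2\re\langle f,w_t\rangle .
\]
Since $\|q+w\|$ and $\|q\|$ are constant,
$\re\langle q+w,w_t\rangle=-\re\langle w,q_t\rangle$. Thus
\begin{align*}
\mathcal E'={}&\int(\partial_tn_a+\theta'')|w|^2+2\re\int\nu\,\bar w\cdot q_t
+2\gamma'\re\langle w,q_t\rangle\\
&-2\re\langle f,w_t\rangle+B\big(t^{-2}\|\nabla\Psi\|^2\big)' .
\end{align*}
The first term is $O(D^2/t)$ by Proposition \ref{app}(iii). The second is at
most
\[
2\|\nabla\Psi\|\,\|\nabla(\bar w\cdot q_t)\|\lesssim tD\cdot t^{-2}D .
\]
The third is $O(D^2/t)+O(t^\infty)$, by \eqref{gamma} and
$|\langle w,q_t\rangle|\lesssim D/(\lambda t)$. The fourth is $O(t^\infty)$, as
one sees by inserting \eqref{w} and moving $\cH_a$ onto $f$. The last is at
most $2Bt^{-2}\|\nabla\Psi\|\,\|\nabla\Psi_t\|\le2BD^2/t$. Consequently
\[
\mathcal E'\le\frac{C_0}{t}\,\mathcal E+C_Kt^K
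\]
for every $K$, with $C_0$ independent of $K$. Since $\mathcal E(t_*)=0$, for
$K>C_0$ we obtain
\[
\mathcal E(t)\le C_K\int_{t_*}^t\Big(\frac ts\Big)^{C_0}s^K\,ds\le C_Kt^{K+1}.
\]
For small $t_0$ this improves the assumption $D\le t$, which therefore holds
throughout. So $D=O(t^\infty)$, and then $\gamma=O(t^\infty)$ by \eqref{gamma}.
The lemma follows, because $v=e^{i\theta}((e^{i\gamma}-1)q+e^{i\gamma}w)$. \fim

\begin{lemm}\label{high}
Let $k\ge3$. There is an exponent $m_k$ such that, if $Z_k\le A$ on $[t_*,t]$,
then
\[
Z_{k+1}(t)\le C\sup_{t_*\le s\le t}s^{-m_k}Z_k(s)+O(t^\infty),
\]
with constants depending on $k$ and $A$.
\end{lemm}

\pf Call a quantity harmless if it is bounded by $Ct^{-m}Z_k+O(t^\infty)$ for
some $m$ depending on $k$. Let $z=v_t$. Then
\[
iz=\cL v+g_0,\qquad g_0=nv+\nu E_a+e^{i\theta}f .
\]
Thus $\|g_0\|_{H^k}$ and $\|z\|_{H^{k-1}}$ are harmless, and
$\Delta v=-i\cJ z+\cJ g_0$. We find
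\[
iz_t=\cL z+nz+\nu_tE+g_1,\qquad
\nu_{tt}-\Delta\nu=2\im(\bar E\cdot\cJ z)+g_2,
\]
where
\begin{align*}
g_1&=(\partial_tn_a)v+\nu\,\partial_tE_a+\partial_t(e^{i\theta}f),\\
g_2&=2\re\big(\bar E\cdot\cJ g_0+2\nabla\bar E_a\cdot\nabla v
+\Delta\bar E_a\cdot v\big)+2|\nabla v|^2 .
\end{align*}
Both have harmless $H^k$ norms. Put
\[
I^2=\sum_{|\beta|\le k}\Big(\langle\cJ\partial^\beta z,\partial^\beta z\rangle
+\tfrac12\|\partial^\beta\nu_t\|^2+\tfrac12\|\nabla\partial^\beta\nu\|^2\Big).
\]
In the derivative of $I^2$, the two coupling terms of top order cancel:
\[
2\im\langle E\,\partial^\beta\nu_t,\cJ\partial^\beta z\rangle
+2\int\partial^\beta\nu_t\,\im(\bar E\cdot\cJ\partial^\beta z)=0 .
\]
The commutators of $\partial^\beta$ with $n$, $E$ and $\bar E$ have harmless
$L^2$ norms, since $\|[\partial^\beta,g]h\|\lesssim\|g\|_{H^k}\|h\|_{H^{k-1}}$.

There remains $2\im\langle n\partial^\beta z,\cJ\partial^\beta z\rangle$, whose
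modulus is at most $\|[\cJ,n]\partial^\beta z\|\,\|\partial^\beta z\|$. The
symbol of $\cJ$ satisfies $|\cJ(\xi)-\cJ(\xi')|\,|\xi'|\lesssim|\xi-\xi'|$. By
Young's inequality,
$\|[\cJ,n]\partial^\beta z\|\lesssim\|n\|_{H^3}\|z\|_{H^{k-1}}$, which is
harmless.

So $(I^2)'$ is bounded by $I$ times a harmless quantity. Moreover,
$I(t_*)=O(t_*^\infty)$, and $Z_{k+1}$ is bounded by $CI$ plus a harmless
quantity. Integration in time finishes the proof. \fim

\noindent\textbf{Proof of Theorem \ref{t2}.} We may assume that $m_3\ge1$.
Suppose that $Z_3\le t^{m_3}$ on $[t_*,t_1]$. Lemma \ref{high} gives
$Z_4\le C$ there. By interpolation and Lemma \ref{low},
\[
Z_3\lesssim Z_0^{1/4}Z_4^{3/4}=O(t^\infty).
\]
For small $t_0$ this improves the assumption. By continuity and Lemma
\ref{lwp}, the solution exists on $[t_*,t_0]$ and $Z_3=O(t^\infty)$. Induction
with Lemma \ref{high} gives, on the same interval,
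\begin{equation}\label{final}
Z_k(t)+\|\nu_t(t)\|_{\dot H^{-1}}\le C_{k,K}\,t^K\qquad\text{for all }k,K,
\end{equation}
uniformly in $t_*$.

Now let $t_*\to0$. By \eqref{final} and the equations, the solutions and all
their time derivatives are bounded in every $H^k$ on compact subintervals of
$(0,t_0]$. A subsequence converges in $C^\infty_{loc}((0,t_0]\times\R^3)$. The
limit solves \eqref{Z}, belongs to
$C^\infty((0,t_0];H^\infty\times H^\infty)$, and satisfies \eqref{final}. Its
energy is finite, because $\partial_tn_a(t)\in C_c^\infty(\R^3)$ belongs to
$\dot H^{-1}$. Its mass is constant and tends to $M$ as $t\to0$. The
asymptotics follow from \eqref{final} and Proposition \ref{app}(ii). \fim

\begin{thebibliography}{99}

\bibitem{BZS} O. B. Budneva, V. E. Zakharov and V. S. Synakh, Certain models
for wave collapse, \emph{Sov. J. Plasma Phys.} 1 (1975), 335--338.

\bibitem{DZ} L. M. Degtyarev and V. E. Zakharov, Dipole character of the
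collapse of Langmuir waves, \emph{JETP Lett.} 20 (1974), 164--165.

\bibitem{FP} L. G. Farah and A. Pastor, On the periodic
Schr\"odinger--Boussinesq system, arXiv preprint, May 2009.

\bibitem{GLM} T.-E. Ghoul, J. Liu and N. Masmoudi, Asymptotic stability of
self-similar blow-up for the two-dimensional Zakharov system,
arXiv:2611.16731.

\bibitem{GM} L. Glangetas and F. Merle, Existence of self-similar blow-up
solutions for Zakharov equation in dimension two. Part I, \emph{Comm. Math.
Phys.} 160 (1994), 173--215.

\bibitem{GSS} M. Grillakis, J. Shatah and W. Strauss, Stability theory of
solitary waves in the presence of symmetry I, \emph{J. Funct. Anal.} 74
(1987), 160--197.

\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd
ed., Springer, 1976.

\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, Renormalization and blow up
for charge one equivariant critical wave maps, \emph{Invent. Math.} 171
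(2008), 543--615.

\bibitem{KS} J. Krieger and T. Schmid, Finite time blow up for the energy
critical Zakharov system I, II, arXiv:2407.19971 and arXiv:2407.19972.

\bibitem{Len} E. Lenzmann, Uniqueness of ground states for pseudorelativistic
Hartree equations, \emph{Anal. PDE} 2 (2009), 1--27.

\bibitem{Liu} J. Liu, Finite-time blow-up for radial negative-energy solutions
of the Zakharov system in two and three dimensions, arXiv:2611.38976.

\bibitem{Mas} V. Masselin, Existence of a solution for a system related to the
singularity for the 3D Zakharov system, \emph{Adv. Differential Equations} 6
(2001), 1153--1172.

\bibitem{M90} F. Merle, Construction of solutions with exactly $k$ blow-up
points for the Schr\"odinger equation with critical nonlinearity, \emph{Comm.
Math. Phys.} 129 (1990), 223--240.

\bibitem{M96} F. Merle, Blow-up results of viriel type for Zakharov equations,
\emph{Comm. Math. Phys.} 175 (1996), 433--455.

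\bibitem{OT} T. Ozawa and Y. Tsutsumi, Existence and smoothing effect of
solutions for the Zakharov equations, \emph{Publ. Res. Inst. Math. Sci.} 28
(1992), 329--361.

\bibitem{PSSW} G. C. Papanicolaou, C. Sulem, P.-L. Sulem and X. P. Wang,
Singular solutions of the Zakharov equations for Langmuir turbulence,
\emph{Phys. Fluids B} 3 (1991), 969--980.

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical
Physics I: Functional Analysis}, Academic Press, 1980.

\bibitem{Rob} P. A. Robinson, Nonlinear wave collapse and strong turbulence,
\emph{Rev. Mod. Phys.} 69 (1997), 507--573.

\bibitem{SS} C. Sulem and P.-L. Sulem, \emph{The Nonlinear Schr\"odinger
Equation: Self-Focusing and Wave Collapse}, Springer, 1999.

\bibitem{Yin} Y. Yin, Smooth asymptotically self-similar blow up for the
scalar Zakharov system in dimension 3, arXiv:2611.12052.

\bibitem{Z} V. E. Zakharov, Collapse of Langmuir waves, \emph{Sov. Phys. JETP}
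35 (1972), 908--914.

\bibitem{ZS} V. E. Zakharov and L. N. Shur, Self-similar regimes of wave
collapse, \emph{Sov. Phys. JETP} 54 (1981), 1064--1070.

\end{thebibliography}
\end{document}
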